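# Doubly robust inference with n/log n covariates: complex weights and a sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many covariates can be adjusted for, without sparsity, while keeping doubly robust root-$n$ confidence intervals for an average treatment effect. For designs with balanced leverage the answer is $p\asymp n/\log n$. If $p\le cn/\log n$, a polynomial-time interval has asymptotically exact coverage whenever a logistic propensity model or a generalized linear outcome model is correct. The other model may be arbitrarily wrong, and the covariate law is unknown. If $p\ge C_\varepsilon n/\log n$, no estimator attains even the rate $n^{-\varepsilon}$. The method is to solve the usual estimating equations with complex random weights satisfying $Ew=1$ and $Ew^k=0$ for all $k\ge2$. For a general class of possibly misspecified Z-estimators, these weights reduce the remainder in the linear expansion from order $p/n$ to order $\sqrt p/n$.

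## 1. Introduction

A confidence interval for a treatment effect is *doubly robust* if it is valid when either the propensity model or the outcome model is correct. How large can these models be?

### Previous results

**Sparse models.** Tan (2020) constructed such intervals for a linear outcome model, assuming that both limiting coefficient vectors have $o(\sqrt n/\log p)$ nonzero entries. Smucler, Rotnitzky and Robins (2019) and Ghosh and Tan (2022) covered nonlinear outcome models. Liu, Wang and Wang (2023), building on Athey, Imbens and Wager (2018) and Wang and Shah (2024), require this sparsity only of the correct model. The black-box bound of Gu, Yin, Cai and Fan (2026) contains the squared estimation error, which is $p/n$ for a $p$-dimensional model. In all these results the correct model has $o(\sqrt n)$ active terms.

**Dense models.** Plug-in estimators generally break down at $p\asymp\sqrt n$ (Portnoy 1988; Cattaneo, Jansson and Ma 2019). For non-Gaussian designs, the best range I know is $p\ll n^{2/3}$. It is due to Su, Mou, Ding and Wainwright (2023) for logistic propensity weighting, and to Lin, Su, Mou, Ding and Wainwright (2024) for jackknifed Z-estimators. Bonhomme, Jochmans, Newey and Weidner (2026) construct moment functions that are orthogonal to any chosen order.

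**Larger dimensions under extra structure.** Larger $p$ has been reached in three settings:

- Linear models and linear projections (Cattaneo, Jansson and Newey 2018; Liu, Mukherjee, Newey and Robins 2017). Here Chang and Kuchibhotla (2026) allow $p\log^2n=o(n)$ for projection parameters.
- Gaussian or similarly structured covariates (Sur and Candès 2019; Celentano and Wainwright 2023; Chen, Liu and Mukherjee 2024).
- Functionals with dimension-free bounds on their higher derivatives (Koltchinskii and Li 2023; Chang and Kuchibhotla 2026). Such bounds fail in our setting, where the second derivative of the population score can have norm of order $\sqrt p$.

### What is new

1. **Theorem 1** gives doubly robust, asymptotically exact intervals up to $p\asymp n/\log n$. It uses no sparsity, no distributional form for the covariates, and no condition on the limit of the wrong model.
2. **Theorem 2** shows that $n/\log n$ is optimal up to a constant, even when both models are correct and the covariate law is known.
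3. **Theorem 3** gives an asymptotically linear expansion in the same range for general analytic estimating equations of index form. It includes misspecified logistic regression.

These results concern $p<n$, and they do not replace the sparse theory for $p\gg n$. The constants are not optimized.

### The idea

Let $w=2e^{i\vartheta}$, where $\vartheta$ has density $(1+\cos\vartheta)/(2\pi)$ on $[-\pi,\pi]$. Then $Ew=1$ and $Ew^k=0$ for all $k\ge2$. Hence, for every $G$ holomorphic near the disc $\{|a|\le2\}$,

$$E\,G(w)=G(0)+G'(0).\tag{1}$$

So adding an observation with weight $w$ changes a holomorphic statistic, on average, by exactly its first-order term. All the higher-order terms, which cause the many-covariate bias, vanish.

We replace the population by weighted observations one at a time. By (1), the root of the estimating equation is then almost a martingale. Martingale concentration keeps it inside the region where it is holomorphic.

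Imaginary noise was used by Stefanski (1989) and Stefanski and Cook (1995) to undo Gaussian measurement error. For polynomial statistics, averaging over our weights deletes the diagonal terms, as the U-statistics of Robins, Li, Tchetgen and van der Vaart (2008) do. I know of no earlier use of (1) for estimating equations. Fitting the two nuisances on separate folds follows Newey and Robins (2018). The lower bound uses moment matching, as in Lepski, Nemirovski and Spokoiny (1999).

**Notation.** We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. The symbols $\top$ and $*$ denote transpose and conjugate transpose. Throughout, $n\ge3$.

## 2. Results

### 2.1 Setting

We observe i.i.d. copies $Z_1,\dots,Z_n$ of $Z=(X,T,Y)$, with $T\in\{0,1\}$. Put

$$\pi(X)=P(T=1\mid X),\qquad m(X)=E(Y\mid T=1,X),\qquad \mu=E\,m(X).$$

Under unconfoundedness, $\mu$ is the mean potential outcome under treatment.

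Let $f=f(X)\in\mathbb R^p$ be features whose span contains the constants, with $\Sigma=Eff^\top$ invertible. The design enters only through

$$D=\big\|f^\top\Sigma^{-1}f\big\|_{L^{\log n}}\ \ge p .$$

We have $D\le Cp$ for bounded features with $\Sigma\succeq cI$, and for indicators of cells with comparable probabilities. We have $D\le C(p+\log n)$ if $\Sigma^{-1/2}f$ is sub-Gaussian. Some condition of this kind is necessary: with $p$ cells of unrestricted probabilities, the minimax error is at least of order $p/(n\log n)$ (Zeng, Balakrishnan, Han and Kennedy 2024).

Fix a known $B\ge1$ and assume

$$|Y|\le B,\qquad \pi(X)\ge1/B,\qquad \operatorname{Var}(Y\mid T=1,X)\ge1/B.\tag{2}$$

Let $\psi$ be a real-analytic inverse link on $\mathbb R$ with $\psi'>0$, such as the identity, logistic, probit or exponential function. The two models are:

- **(PS)** $\pi=\operatorname{expit}(f^\top\gamma)$ for some $\gamma$ with $|f^\top\gamma|\le B$ almost surely.
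- **(OR)** $m=\psi(f^\top\alpha)$ for some $\alpha$ with $|f^\top\alpha|\le B$ almost surely.

### 2.2 The estimator

Each nuisance regression is described by a triple $(S,V,g)$. It is $(1,T,\operatorname{expit})$ for the propensity and $(T,Y,\psi)$ for the outcome.

Choose $\beta\in(0,1]$ and $\kappa>0$ so that both links are holomorphic with $\operatorname{Re}g'\ge\kappa$ on a neighbourhood of $\mathcal R_2$, where

$$\mathcal R_t=\{u\in\mathbb C:\ |\operatorname{Re}u|\le B+t\beta,\ |\operatorname{Im}u|\le t\beta\}.$$

Let $[u]$ be the point of $\mathcal R_1$ nearest to $u$. Let $\tilde g$ equal $g$ on $[-B,B]$ and continue along its tangent lines outside that interval.

**One fit.** Given $N$ observations and independent copies $w_i$ of $w$, put

$$F(\theta)=\frac1N\sum_i w_iS_if_i\{g(f_i^\top\theta)-V_i\},\qquad \hat\Sigma=\frac1N\sum_if_if_i^\top .\tag{3}$$

Let $\Pi$ be the projection, in the norm $|\theta|_N=(\theta^*\hat\Sigma\theta)^{1/2}$, onto the polytope
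$$K=\{\theta\in\mathbb C^p:f_i^\top\theta\in\mathcal R_1\text{ for all }i\}.$$

1. Start at $\theta=0$ and repeat $\theta\leftarrow\Pi\{\theta-\hat\Sigma^{-1}F(\theta)/\log N\}$ for $\lceil\log^3N\rceil$ steps.
2. Compute the real solution $\tilde\theta$ of $\sum_iS_if_i\{\tilde g(f_i^\top\theta)-V_i\}=0$.
3. Return $\hat\theta=\theta$ if $|\theta-\tilde\theta|_N\le(\log N)^{-1/4}$. Otherwise return $\hat\theta=\tilde\theta$.

Each projection is a convex quadratic program, and step 2 is a convex minimization. Any quantity that is undefined, for example because a Gram matrix is singular, is set to zero.

**One replicate.** Give the observations independent uniform labels $L_i\in\{1,2,3\}$ and independent weights $w_i$. Fit $\hat\gamma$ on fold 1 and $\hat\alpha$ on fold 2. Set $\hat\pi=\operatorname{expit}([f^\top\hat\gamma])$ and $\hat m=\psi([f^\top\hat\alpha])$, and compute

$$\hat\mu_1=\frac{\sum_{L_i=3}w_i\,\varphi(Z_i;\hat m,\hat\pi)}{\sum_{L_i=3}w_i},\qquad \varphi(Z;m,\pi)=m+\frac{T(Y-m)}{\pi}.$$

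Let $\hat\mu^w\in\mathbb C$ be the average of this quantity over the three cyclic rotations of the folds.

**The interval.** Fix $q\ge1$ and compute $\hat\mu^{(1)},\dots,\hat\mu^{(q)}$ from $q$ independent draws of the weights. The real parts give the estimate, and the imaginary parts give its standard error:

$$\hat\mu=\frac1q\sum_{b=1}^q\operatorname{Re}\hat\mu^{(b)},\qquad \widehat{\rm se}^{\,2}=\frac{q+1}{2q^2}\sum_{b=1}^q(\operatorname{Im}\hat\mu^{(b)})^2 .$$

**Population fits.** Let $\bar\theta$ be the real solution of $E[Sf\{\tilde g(f^\top\theta)-V\}]=0$. It exists and is unique by strong convexity, and it is the true coefficient when the model is correct. Call the two solutions $\bar\gamma$ and $\bar\alpha$. Put $\bar\pi=\operatorname{expit}([f^\top\bar\gamma])$, $\bar m=\psi([f^\top\bar\alpha])$ and $\bar\mu=E\varphi(Z;\bar m,\bar\pi)$. Then

$$\bar\mu-\mu=E[(\pi/\bar\pi-1)(m-\bar m)].\tag{4}$$

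### 2.3 The threshold

**Theorem 1.** There is $c=c(B,\psi)>0$ with the following property. Consider any sequence of distributions and feature maps that satisfies (2), $D\le cn/\log n$, and at least one of (PS) and (OR).

(i) There is a real mean-zero function $\ell$, with variance $\sigma^2$ bounded above and away from zero, such that
$$\hat\mu^w-\mu=\frac1n\sum_iw_i\ell(Z_i)+o_P(n^{-1/2}).$$

(ii) We have $\sqrt n(\hat\mu-\mu)/\sigma\Rightarrow N(0,1+1/q)$ and $(\hat\mu-\mu)/\widehat{\rm se}\Rightarrow t_q$.

(iii) If both models hold, then $\ell=\varphi(Z;m,\pi)-\mu$, the efficient influence function of Hahn (1998).

If neither model holds, but $|f^\top\bar\gamma|\le B$ and $|f^\top\bar\alpha|\le B$ almost surely, then (i) and (ii) hold with $\bar\mu$ in place of $\mu$.

Because the sequence is arbitrary, the $t_q$ interval has asymptotically exact coverage uniformly over the union of the two models. Letting $q\to\infty$ slowly enough removes the factor $1+1/q$. In the last case of the theorem, the bias (4) is a product of approximation errors and contains no estimation error.

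**Theorem 2.** Let $X$ be uniform on $\{1,\dots,p\}$ and let $f$ be the vector of cell indicators, so that $D=p$. Take $\psi=\operatorname{expit}$ and $B=5$. Let $\mathcal P_d$ be the set of laws that satisfy (2) and both models, with at most $d$ nonzero coefficients in each.

For each $\varepsilon\in(0,1/4]$ there is $C_\varepsilon$ such that, for all large $n$, all $p\ge C_\varepsilon n/\log n$ and all $\sqrt n\le d\le p$,

$$\inf_{\tilde\mu}\sup_{P\in\mathcal P_d}P\Big(|\tilde\mu-\mu|\ge\frac dp\,n^{-\varepsilon}\Big)\ge\frac13 .$$

The infimum is over all estimators, including randomized ones.

Take $d=p$. Then the optimal rate passes from $n^{-1/2}$ to no better than $n^{-\varepsilon}$ as $p$ crosses a constant-factor window around $n/\log n$. The theorem also shows that the square-root barrier returns just above this window. For $C_\varepsilon n/\log n\le p\le n$, sparsity $d=n^{1/2+2\varepsilon}$ already rules out root-$n$ estimation.

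### 2.4 General estimating equations

Now let $Z$ be an arbitrary random element, and consider

$$s(z,\theta)=x(z)\,\rho\big(z,x(z)^\top\theta\big),\qquad x(z)\in\mathbb R^{p\times k},$$

where $\rho$ takes values in $\mathbb C^k$ and $k$ is fixed. Given $\theta^\circ\in\mathbb R^p$, write $s_0=s(\cdot,\theta^\circ)$, $\dot s_0=\partial_\theta s(\cdot,\theta^\circ)$ and $J=E\dot s_0$. Assume the following for some $A\ge1$ and some number $D\ge p$.

- **(Z1)** Almost surely, $\rho(Z,\cdot)$ is holomorphic on the ball of radius $1/A$ about $x^\top\theta^\circ$. Its first two derivatives have operator norm at most $A$ there.
- **(Z2)** $Es_0=0$, and each of $\|Exx^\top\|$, $\|Es_0s_0^*\|$ and $\|J^{-1}\|$ is at most $A$.
- **(Z3)** $\big\||x|^2+|s_0|^2\big\|_{L^{\log n}}\le AD$.

Neither convexity nor correct specification is assumed.

**Theorem 3.** Fix $0<r\le1/(128A^3)$. There are $c,C>0$, depending only on $(A,k,r)$, such that the following holds when $D\le cn/\log n$.

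With probability at least $1-C/n$, the equation $\sum_iw_is(Z_i,\theta)=0$ has exactly one solution $\theta^w$ with $\max_i|x(Z_i)^\top(\theta^w-\theta^\circ)|\le r$. For each unit vector $v$ and each $t>0$, with probability at least $1-C/t^2-C/n$,

$$\Big|v^\top(\theta^w-\theta^\circ)+\frac1n\sum_iw_i\,v^\top J^{-1}s_0(Z_i)\Big|\le t\,\frac{\sqrt D}{n}.\tag{5}$$

For the unweighted root, the remainder is in general of order $p/n$ (Lin et al. 2024). For generalized linear models, Section 4 shows that the algorithm above finds $\theta^w$.

### 2.5 Standard tools

Besides Hoeffding's inequality, we use the following three results.

- **Freedman (1975).** Let a real martingale start at zero, with increments bounded by $L$ and predictable quadratic variation at most $V$. Its maximum modulus exceeds $t$ with probability at most $2\exp\{-t^2/(2V+2Lt)\}$.
- **Matrix Bernstein (Tropp 2012, Theorem 1.6).** Let $W_i$ be independent centred complex $p\times p$ matrices with $\|W_i\|\le L$. Suppose $\|\sum EW_iW_i^*\|$ and $\|\sum EW_i^*W_i\|$ are at most $V$. Then $\|\sum W_i\|>t$ with probability at most $2p\exp\{-t^2/(2V+2Lt)\}$.
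- **Dual Sudakov (Ledoux and Talagrand 1991, §3.3).** Let $\nu$ be a norm on a Euclidean space and $\mathbf g$ a standard Gaussian vector. The Euclidean ball of radius $\varrho$ is covered by at most $\exp\{C\varrho^2(E\nu(\mathbf g))^2/t^2\}$ balls of $\nu$-radius $t$.

## 3. Proof of Theorem 3

Translate so that $\theta^\circ=0$, and put $h=D/n$. Constants depend only on $(A,k,r)$. The hypothesis lets us take $h\log n$ as small as needed, which also makes $n$ large. By (Z1), whenever $|x^\top\theta|<1/A$,

$$|u^\top\{s(z,\theta)-s_0(z)\}|\le A\,|x^\top u|\,|x^\top\theta|\qquad(u\in\mathbb C^p).\tag{6}$$

### Step 1. Reduction to a finite population

Draw $M=n^5$ independent points from $P$, and let $\bar P$ be their empirical law. Then draw $Z_1,\dots,Z_n$ from these points with replacement. Given that no index is drawn twice, the sample has law $P^n$. So its unconditional law is within $n^2/M$ of $P^n$ in total variation.

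By (Z3) and Markov's inequality, $P(|x|^2+|s_0|^2>e^6AD)\le n^{-6}$. Also, each of $s_0$, $xx^\top$, $s_0s_0^*$ and $\dot s_0$ has expected squared norm at most $CD^2$. A union bound and Chebyshev's inequality show that, with probability at least $1-C/n$,

$$\begin{gathered}|x|^2+|s_0|^2\le CD\ \text{ at all }M\text{ points},\qquad \|\bar Pxx^\top\|\le2A,\qquad \|\bar Ps_0s_0^*\|\le2A,\\ |\bar Ps_0|\le1/n,\qquad \|\bar P\dot s_0-J\|\le1/n .\end{gathered}\tag{7}$$

It therefore suffices to fix such a $\bar P$ and prove the theorem for i.i.d. draws from it. Write $\|\theta\|_\infty$ for the maximum of $|x^\top\theta|$ over the $M$ points, so that $\|\theta\|_\infty\le C\sqrt D|\theta|$. Let
$$U=\{\theta\in\mathbb C^p:\|\theta\|_\infty<2r\}.$$
By (6) and (7), every $\theta\in U$ satisfies $|s(z,\theta)|\le C\sqrt D$ and $|\bar Ps(\cdot,\theta)|\le C$.

### Step 2. The root is a holomorphic function of the measure

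Let $Q\in\mathbb C^M$ be a complex measure on the $M$ points, with total variation measure $|Q|$. Put $F_Q(\theta)=Qs(\cdot,\theta)$. Call $Q$ *$\lambda$-tame* if

$$\big\||Q|xx^\top\big\|<8A\lambda,\qquad\|Q\dot s_0-J\|<\lambda/(8A).$$

If $Q$ is 2-tame and $\theta\in U$, then (Z1) and Cauchy–Schwarz give

$$\|\partial_\theta F_Q(\theta)-J\|\le\frac1{4A}+2rA\cdot16A\le\frac1{2A}.$$

Hence $\|(\partial_\theta F_Q)^{-1}\|\le2A$, and $\theta\mapsto\theta-J^{-1}F_Q(\theta)$ is $\frac12$-Lipschitz on the convex set $U$. This has three consequences for 2-tame $Q$.

(a) $F_Q$ has at most one root in $U$. We denote it by $\theta(Q)$.

(b) If $\|\theta\|_\infty\le r$ and $|F_Q(\theta)|\le c/\sqrt D$, then $\theta(Q)$ exists and $|\theta(Q)-\theta|\le2A|F_Q(\theta)|$. Indeed, the closed ball of that radius about $\theta$ lies in $U$, and the contraction maps it into itself.

(c) The 2-tame measures with a root in $U$ form an open set, on which $\theta(Q)$ is holomorphic. This follows from (a) and the holomorphic implicit function theorem.

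### Step 3. A path from the population to the weighted sample

For $0\le j\le n$, put

$$Q_j=\frac1n\sum_{i\le j}w_i\delta_{Z_i}+\Big(1-\frac jn\Big)\bar P .$$

By (7) and (b), $\theta_0=\theta(Q_0)$ exists and $|\theta_0|\le2A/n$.

We define $\theta_j$ recursively. Let $\tau$ be the first $j$ at which $Q_j$ is not 1-tame or $\|\theta_j\|_\infty>r$, with $\tau=\infty$ if there is none. Set $\theta_{j+1}=\theta(Q_{j+1})$ if $j<\tau$, and $\theta_{j+1}=\theta_j$ otherwise.

To see that this is well defined, let $j<\tau$. Take $|a|\le3/n$ and $|b|\le c_1/\sqrt D$, where $c_1$ is a small constant. For each point $z$, the measure $Q=Q_j+a\delta_z+b\bar P$ is 2-tame, and $|F_Q(\theta_j)|\le C(\sqrt D|a|+|b|)$. By (b) its root exists, and

$$|\theta(Q_j+a\delta_z+b\bar P)-\theta_j|\le C(\sqrt D|a|+|b|).\tag{8}$$

The measure $Q_{j+1}$ is of this form, with $a=w_{j+1}/n$ and $b=-1/n$.

### Step 4. Size, drift and covariance of one step

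Let $\Delta_{j+1}=\theta_{j+1}-\theta_j$, and let $E_j$ denote expectation given $(Z_i,w_i)_{i\le j}$. We claim that, for every vector $y$ determined by the first $j$ steps,

$$|\Delta_{j+1}|\le\frac{C\sqrt D}n,\qquad|E_j\Delta_{j+1}|\le\frac{C\sqrt D}{n^2},\qquad E_j|y^\top\Delta_{j+1}|^2\le\frac{C|y|^2}{n^2}.\tag{9}$$

We may assume $j<\tau$. The first bound follows from (8).

*Drift.* Put $Q'=Q_j-\bar P/n$ and $G(b)=\theta(Q_j+b\bar P)$. The map $a\mapsto\theta(Q'+a\delta_z/n)$ is holomorphic on $|a|<3$. By (1),

$$E_w\,\theta(Q'+w\delta_z/n)=\theta(Q')+\frac1n\,d\theta(Q')[\delta_z].$$

The differential $d\theta(Q')$ is linear, so averaging over $z\sim\bar P$ gives

$$E_j\theta_{j+1}=G(-1/n)+\frac1nG'(-1/n).$$

By (8), $|G(b)-G(0)|\le C/\sqrt D$ on $|b|\le c_1/\sqrt D$. Cauchy's estimate gives $|G''|\le C\sqrt D$ on the disc of half that radius. Taylor's formula at $-1/n$ now shows that $E_j\theta_{j+1}=G(0)+O(\sqrt D/n^2)$. This is the second bound.

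*Covariance.* Write $\Delta=\Delta_{j+1}$ and $H_j=\partial_\theta F_{Q_j}(\theta_j)$. Expanding the equation $F_{Q_{j+1}}(\theta_{j+1})=0$ gives

$$H_j\Delta=-\xi/n-R,\qquad\xi=w_{j+1}s(Z_{j+1},\theta_{j+1})-\bar Ps(\cdot,\theta_{j+1}),\tag{10}$$

where the Taylor remainder satisfies $|u^\top R|\le A\,|Q_j|\big[|x^\top u||x^\top\Delta|^2\big]$. By (6) and (7), $E_j|u^\top\xi|^2\le C|u|^2$.

Let $\Lambda=\sup_{|y|=1}E_j|y^\top\Delta|^2$, which is finite. Cauchy–Schwarz and tameness give

$$|u^\top R|^2\le C|\Delta|^2\;|Q_j|\big[|x^\top u|^2|x^\top\Delta|^2\big].$$

Here $|\Delta|^2\le CD/n^2$, and $E_j|x^\top\Delta|^2\le CD\Lambda$ at each fixed point. Therefore

$$E_j|u^\top R|^2\le Ch^2\Lambda|u|^2.\tag{11}$$

Multiply (10) by $u^\top=y^\top H_j^{-1}$ and take the supremum over unit $y$. We obtain $\Lambda\le C/n^2+Ch^2\Lambda$. Since $h$ is small, $\Lambda\le C/n^2$. This proves (9).

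### Step 5. The path is not stopped

Fix one of the $M$ points and one column $y$ of its matrix $x$. Consider the real or imaginary part of $y^\top\theta_j$. By (9), its initial value and accumulated drift are at most $Ch$. Its martingale part has increments at most $Ch$ and predictable quadratic variation at most $Ch$. Freedman's inequality and a union bound give

$$P\Big(\max_j\|\theta_j\|_\infty>r\Big)\le CMe^{-c/h}.$$

For tameness, note that

$$Q_j\dot s_0-\bar P\dot s_0=\frac1n\sum_{i\le j}\{w_i\dot s_0(Z_i)-\bar P\dot s_0\},\qquad |Q_j|\le\Gamma_j:=\bar P+\frac2n\sum_{i\le j}\delta_{Z_i}.$$

Each of $\dot s_0\dot s_0^*$, $\dot s_0^*\dot s_0$ and $(xx^\top)^2$ is $\preceq CDxx^\top$. So matrix Bernstein applies with $L,V\le Ch$, both to the displayed sum and to the centred sample average of $xx^\top$. It shows that every $Q_j$ is 1-tame, outside an event of probability $Cnpe^{-c/h}$.

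Thus $P(\tau\le n)\le Cn^5e^{-c/h}\le1/n$ when $h\log n$ is small enough.

On $\{\tau>n\}$, the vector $\theta^w=\theta_n$ is the required root. Since $Q_n$ is supported on the sample, the Jacobian bound of Step 2 holds for $Q_n$ on the whole convex set $\{\max_i|x(Z_i)^\top\theta|\le r\}$. This gives uniqueness on that set.

### Step 6. Linearization

Put $u^\top=v^\top J^{-1}$ and $x_i=x(Z_i)$. Summing (9) gives $E_i|y^\top(\theta_j-\theta_i)|^2\le C|y|^2/n$ for $i\le j$, whenever $y$ is determined by the first $i$ steps. In particular, $E|x^\top\theta_j|^2\le Ch$ at each fixed point.

For a sample point with $i\le j$, write $\theta_j=\theta_{i-1}+\Delta_i+(\theta_j-\theta_i)$. The first term is independent of $Z_i$. The second satisfies $|x_i^\top\Delta_i|\le Ch$. The third is covered by the conditional bound above. Hence $E(|x_i^\top\theta_j|^2\mid Z_i)\le Ch$, and so

$$E\big[|x_i^\top u|^2|x_i^\top\theta_j|^2\big]\le Ch\quad(i\le j),\qquad E\,\Gamma_j\big[|x^\top u|^2|x^\top\theta_j|^2\big]\le Ch.\tag{12}$$

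Let $\xi^0=w_{j+1}s_0(Z_{j+1})-\bar Ps_0$, which has conditional mean zero, and let $e_j=(J-H_j)^\top u$. By (10),

$$\zeta_{j+1}:=1_{\{j<\tau\}}\Big(v^\top\Delta_{j+1}+\frac{u^\top\xi^0}n\Big)=1_{\{j<\tau\}}\Big(e_j^\top\Delta_{j+1}-u^\top R-\frac{u^\top(\xi-\xi^0)}n\Big).$$

We bound the three terms on the right, each restricted to $\{j<\tau\}$.

- By (6) and (12), the last term has second moment at most $Ch/n^2$.
- By (11), the middle term has second moment at most $Ch^2/n^2$.
- By (Z1), tameness and Cauchy–Schwarz,
$$|e_j|^2\le2|(Q_j\dot s_0-J)^\top u|^2+C\,\Gamma_j\big[|x^\top u|^2|x^\top\theta_j|^2\big].$$
By independence, the first summand has mean at most $Cn^{-1}\bar P|\dot s_0^\top u|^2+C/n^2\le Ch$. The second has mean at most $Ch$ by (12). So (9) bounds the second moment of $e_j^\top\Delta_{j+1}$ by $Ch/n^2$.

Thus $E|\zeta_{j+1}|^2\le Ch/n^2$. Also $|E_j\zeta_{j+1}|\le C\sqrt D/n^2$ by (9). Orthogonality of martingale differences gives

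$$E\Big|\sum_{j=1}^n\zeta_j\Big|^2\le CD/n^2 .$$

On $\{\tau>n\}$, this sum equals the expression inside the modulus in (5), minus $v^\top\theta_0+u^\top\bar Ps_0=O(1/n)$. Chebyshev's inequality completes the proof. ∎

## 4. The algorithm finds the root

The procedure is equivariant under invertible linear changes of $f$, so we now assume $\Sigma=I$. Constants depend only on $(B,\psi)$, and "w.h.p." means with probability tending to one.

**Lemma 4.** Assume (2), and let $n/4\le N\le n$. For every sufficiently small constant $r>0$ there is $c>0$ such that $D\le cn/\log n$ implies the following.

(a) $|\hat\theta-\bar\theta|\to0$ in probability.

(b) If $|f^\top\bar\theta|\le B$ almost surely, then w.h.p. the function $F$ in (3) has exactly one root $\theta^w$ with $\max_i|f_i^\top(\theta^w-\bar\theta)|\le r$, and $|\hat\theta-\theta^w|\le N^{-2}$.

**Proof.** We have $P(|f|^2>e^6D)\le n^{-6}$. Hence $E|f|^{2l}1\{|f|^2>e^6D\}\le D^ln^{-3}$ for $l=1,2$.

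Fix a small constant $\epsilon>0$. Truncation and matrix Bernstein show that, if $c$ is small enough, then for each fixed function $a(Z,w)$ with $|a|\le C$, w.h.p.

$$\max_i|f_i|^2\le e^6D,\qquad\Big\|\frac1N\sum_ia_if_if_i^\top-E[aff^\top]\Big\|\le\epsilon .\tag{13}$$

In particular, $\frac12I\preceq\hat\Sigma\preceq2I$ and $N^{-1}\sum_iS_if_if_i^\top\succeq I/(2B)$.

*Part (a).* Since $\tilde g'\ge\kappa$, strong convexity gives $|\bar\theta|\le C$. It also gives, w.h.p.,

$$|\tilde\theta-\bar\theta|\le C\Big|\frac1N\sum_iS_if_i\{\tilde g(f_i^\top\bar\theta)-V_i\}\Big| .$$

This average is centred, with second moment at most $CN^{-1}E[|f|^2(1+|f^\top\bar\theta|^2)]\le CD/N$. So $|\tilde\theta-\bar\theta|=O_P((\log N)^{-1/2})$. Step 3 of the algorithm now gives (a).

*Part (b).* Theorem 3, with $k=1$ and $\rho(Z,u)=S\{g(u)-V\}$, gives existence and uniqueness of $\theta^w$. Taking $r\le\beta$ ensures that $\theta^w\in K$. We will show that w.h.p., for all $\theta\in K$ and with $\delta=\theta-\theta^w$,

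$$\operatorname{Re}\delta^*F(\theta)\ge\frac\kappa{4B}|\delta|^2,\qquad|F(\theta)|\le C|\delta| .\tag{14}$$

Assume (14) for the moment. Since $\Pi$ is nonexpansive, each iteration multiplies $|\theta-\theta^w|_N^2$ by at most $1-c'/\log N+C/\log^2N$, for a constant $c'>0$. So the last iterate is within $N^{-2}$ of $\theta^w$ for large $N$. Taking $\theta=\bar\theta$ in (14) gives
$$|\theta^w-\bar\theta|\le C|F(\bar\theta)|=O_P((\log N)^{-1/2}).$$
Step 3 therefore returns the last iterate w.h.p., and (b) follows.

It remains to prove (14). The second inequality holds because $F(\theta^w)=0$ and $g$ is Lipschitz on $\mathcal R_1$. For the first, put $\eta_i=f_i^\top\bar\theta$, $u_i=f_i^\top\delta$, and

$$\phi_i(u)=S_i\,u^*\{g(\eta_i+u)-g(\eta_i)\},\qquad\mathcal K=\{\delta:\eta_i+f_i^\top\delta\in\mathcal R_2\text{ for all }i\}.$$

If $\theta\in K$, then $\delta\in\mathcal K$. Since $g''$ is bounded on $\mathcal R_2$ and $|f_i^\top\theta^w-\eta_i|\le r$,

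$$\delta^*F(\theta)=\delta^*\{F(\theta)-F(\theta^w)\}=\frac1N\sum_iw_i\phi_i(u_i)+O(r|\delta|^2).$$

Since $\operatorname{Re}g'\ge\kappa$, we also have $\operatorname{Re}N^{-1}\sum_i\phi_i(u_i)\ge\kappa|\delta|^2/(2B)$. For small $r$ and $\epsilon$, it therefore suffices to prove that w.h.p.

$$\Big|\frac1N\sum_i(w_i-1)\phi_i(f_i^\top\delta)\Big|\le C\epsilon|\delta|^2\quad\text{for all }\delta\in\mathcal K,\tag{15}$$

with $C$ independent of $\epsilon$.

Write $\phi_i(u)=S_ig'(\eta_i)|u|^2+\chi_i(u)$. The quadratic part satisfies (15) by (13). The function $\chi_i$ is bounded and Lipschitz on its domain, and $|\chi_i(u)|\le C|u|^3$. So the indices with $|u_i|\le2\epsilon$ contribute at most $C\epsilon|\delta|^2$ in total. This settles the case $|\delta|\le\varrho_0:=\epsilon/(e^3\sqrt D)$.

For larger $\delta$, condition on the observations and let $\varrho=2^l\varrho_0$, with $l\ge1$. By dual Sudakov, $\mathcal K\cap\{|\delta|\le\varrho\}$ contains an $\epsilon^3$-net for the norm $\max_i|f_i^\top\delta|$, with log-cardinality at most $C\epsilon^{-6}\varrho^2D\log N$.

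For a net point $\delta'$, let $I=\{i:|f_i^\top\delta'|>\epsilon\}$. Then $|I|\le2N\varrho^2/\epsilon^2$. Hoeffding's inequality gives

$$P\Big(\Big|\sum_{i\in I}(w_i-1)\chi_i(f_i^\top\delta')\Big|>\epsilon N\varrho^2\Big)\le4\exp(-c'\epsilon^4N\varrho^2).$$

Choose $c$ so that $D\log N/N$ is at most a small multiple of $\epsilon^{10}$. A union bound over all net points and all $l$ then has total probability at most $\sum_l4\exp(-c''\epsilon^64^lN/D)$, which tends to zero.

Finally, let $\varrho/2<|\delta|\le\varrho$, and let $\delta'$ be its net point. Outside $I$ we have $|u_i|\le2\epsilon$, which was handled above. On $I$, replacing $\delta$ by $\delta'$ changes the average by at most $C\epsilon^3|I|/N\le C\epsilon\varrho^2$. This proves (15). ∎

## 5. Proof of Theorem 1

### The influence function

Write $\bar\psi'=\psi'([f^\top\bar\alpha])$, and define

$$\begin{aligned}H_1&=E[\bar\pi(1-\bar\pi)ff^\top],&a_1&=E[\pi(1/\bar\pi-1)(m-\bar m)f],\\H_2&=E[\pi\bar\psi'ff^\top],&a_2&=E[(1-\pi/\bar\pi)\bar\psi'f].\end{aligned}$$

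The eigenvalues of $H_1$ and $H_2$ are bounded above and away from zero. Since $\Sigma=I$, we also have $|a_1|,|a_2|\le C$. Let $\ell=\ell_1+\ell_2+\ell_3$, where

$$\ell_1=-a_1^\top H_1^{-1}f\,(T-\bar\pi),\qquad\ell_2=a_2^\top H_2^{-1}f\,T(Y-\bar m),\qquad\ell_3=\varphi(Z;\bar m,\bar\pi)-\bar\mu .$$

Under (PS) we have $a_2=0$, and under (OR) we have $a_1=0$. In either case $\bar\mu=\mu$ by (4). This gives (iii). In every case of the theorem, each $\ell_j$ has mean zero and bounded variance.

We will prove that

$$\hat\mu_1-\bar\mu=\frac3n\sum_iw_i\,\ell_{L_i}(Z_i)+o_P(n^{-1/2}).\tag{16}$$

Each observation plays each role once in the three rotations. So averaging (16) over the rotations gives the expansion in (i). By passing to subsequences, we may treat the three cases separately.

### Case 1: both population indices are bounded by $B$

Apply Theorem 3 to the observations $(Z_i,L_i)$. Take $\theta^\circ=(\bar\gamma,\bar\alpha,\bar\mu)$, the block-diagonal matrix $x=\operatorname{diag}(f,f,1)$, and

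$$\rho(t_1,t_2,t_3)=\begin{pmatrix}1_{\{L=1\}}\,(\operatorname{expit}t_1-T)\\1_{\{L=2\}}\,T\{\psi(t_2)-Y\}\\1_{\{L=3\}}\,\{t_3-\varphi(Z;\psi(t_2),\operatorname{expit}t_1)\}\end{pmatrix}.$$

The Jacobian is

$$J=\frac13\begin{pmatrix}H_1&0&0\\0&H_2&0\\a_1^\top&-a_2^\top&1\end{pmatrix}.$$

Its inverse is bounded, and $\rho$ is bounded and holomorphic near $x^\top\theta^\circ$. So (Z1)–(Z3) hold with $3D$ in place of $D$. We use the same small $r$ here as in Lemma 4.

The last row of $J^{-1}$ is $3(-a_1^\top H_1^{-1},\,a_2^\top H_2^{-1},\,1)$. By (5), the last coordinate of the root has the expansion (16), with remainder $O_P(\sqrt D/n)=o_P(n^{-1/2})$.

We must identify this coordinate with $\hat\mu_1$. By uniqueness, the first two blocks of the root are the roots in Lemma 4(b). Theorem 3 places their indices in $\mathcal R_1$ at every observation, including those in fold 3, so clipping does not change them. The computed fits differ from these roots by $O(n^{-2})$. Moreover, $\varphi$ is Lipschitz in the clipped indices, and $|\sum_{L_i=3}w_i|\ge n/4$ w.h.p. Hence $\hat\mu_1$ differs from the last coordinate by $O_P(\sqrt D/n^2)$. This proves (16).

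### Case 2: (PS) holds and the outcome model is arbitrary

Condition on which observations are in fold 2, and on their data and weights. Then $\hat m$ is a fixed complex function, bounded by a constant because of the clipping. The remaining $n'=(2/3+o_P(1))n$ observations are i.i.d., with labels uniform on $\{1,3\}$.

Delete the second block of the system in Case 1, and replace $\psi(t_2)$ by $\hat m$. We have $E\varphi(Z;\hat m,\pi)=\mu$ whatever $\hat m$ is. So the population root is $(\bar\gamma,\mu)$, and (Z1)–(Z3) hold with constants that do not depend on $\hat m$. The argument of Case 1 gives

$$\hat\mu_1-\mu=\frac2{n'}\sum_{L_i\ne2}w_i\,\hat\ell_{L_i}(Z_i)+O_P(\sqrt D/n),$$

where $\hat\ell_1$ and $\hat\ell_3$ are defined with $\hat m$ in place of $\bar m$.

The differences $\hat\ell_j-\ell_j$ have conditional mean zero. Their $L^2$ norms are at most

$$C\|\hat m-\bar m\|_{L^2}\le C|\hat\alpha-\bar\alpha|=o_P(1),$$

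by Lemma 4(a). By Chebyshev's inequality, replacing $\hat\ell_j$ by $\ell_j$ costs $o_P(n^{-1/2})$. Since $\ell_2=0$, this proves (16).

### Case 3: (OR) holds and the propensity model is arbitrary

Condition on fold 1 instead, and delete the first block. The function $1/\hat\pi=1+e^{-[f^\top\hat\gamma]}$ is bounded. By Lemma 4(a), $\|1/\hat\pi-1/\bar\pi\|_{L^2}=o_P(1)$. Also $E\varphi(Z;m,\hat\pi)=\mu$ whatever $\hat\pi$ is, and $\ell_1=0$. The argument of Case 2 gives (16).

### The variance is bounded below

The component of $\ell$ orthogonal to all functions of $(X,T)$ is $T(Y-m)\omega$, where $\omega=1/\bar\pi+a_2^\top H_2^{-1}f$. The definitions give $E[\pi\omega\bar\psi'f]=E[\bar\psi'f]$. Since the span of $f$ contains the constants,
$$E[\pi\omega\bar\psi']=E\bar\psi'\ge\kappa .$$
By Cauchy–Schwarz, $E[\pi\omega^2]\ge1/C$. Then (2) gives $\sigma^2\ge1/(BC)$. This completes (i).

### The limit laws

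We have $|\ell|\le C(1+|f|)$, $D=o(n)$, and $E|f|^21\{|f|^2>e^6D\}\to0$. So $\ell$ satisfies Lindeberg's condition.

From $Ew=1$, $Ew^2=0$ and $|w|=2$ we get

$$E(\operatorname{Re}w)^2=E(\operatorname{Im}w)^2=2,\qquad E[\operatorname{Re}w\operatorname{Im}w]=0.$$

By (i) and the multivariate Lindeberg theorem,

$$\frac{\sqrt n}\sigma\big(\hat\mu-\bar\mu,\ \operatorname{Im}\hat\mu^{(1)},\dots,\operatorname{Im}\hat\mu^{(q)}\big)\Rightarrow N\big(0,\operatorname{diag}(1+1/q,2,\dots,2)\big).$$

Both claims in (ii) follow by the continuous mapping theorem. ∎

**The average treatment effect.** Suppose the assumptions hold in both treatment arms. Run the procedure in each arm with the same weights, and subtract the complex replicates. The two expansions in (i) then subtract. The two residual components are supported on $\{T=1\}$ and $\{T=0\}$, so the variance stays bounded below. Hence (ii) holds for the average treatment effect as well.

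## 6. Proof of Theorem 2

In cell $j$, let $\pi=t_j\in[1/2,3/4]$. Let $Y$ be Bernoulli, with mean $1/(4t_j)$ when $T=1$ and mean $1/2$ when $T=0$. The four values of $(T,Y)$ then have probabilities

$$\tfrac14,\qquad t_j-\tfrac14,\qquad\tfrac12(1-t_j),\qquad\tfrac12(1-t_j),$$

all of which are affine in $t_j$. Set $t_j=1/2$ for $j>d$, so that both logistic coefficients vanish in those cells. Every such law lies in $\mathcal P_d$, and $\mu=p^{-1}\sum_j1/(4t_j)$.

Let $N=\lceil(\varepsilon/4)\log n\rceil$ and $y_l=\frac12+\frac l{4N}$ for $0\le l\le N$. Let $\nu_0$ put mass $2^{1-N}\binom Nl$ on $y_l$ for even $l$, and let $\nu_1$ do the same for odd $l$. An $N$th finite difference annihilates polynomials of degree less than $N$. So $\nu_0$ and $\nu_1$ are probability measures with equal moments of all orders below $N$. Consider the two priors under which $t_1,\dots,t_d$ are i.i.d. from $\nu_0$ or from $\nu_1$.

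**The two mixtures are indistinguishable.** Given the covariates, the likelihood is a product over cells. The factor for cell $j$ is a polynomial in $t_j$, of degree at most the number of observations in that cell. So the two mixture laws coincide on the event that every cell has fewer than $N$ observations. The complementary event has probability at most

$$p\binom nNp^{-N}\le n\Big(\frac{en}{p(N-1)}\Big)^{N-1}\le n\Big(\frac{5e}{\varepsilon C_\varepsilon}\Big)^{(\varepsilon/5)\log n}$$

for large $n$ and $C_\varepsilon$. This tends to zero if $C_\varepsilon$ is large enough. So the total variation distance between the mixtures tends to zero.

**The targets are separated.** The finite-difference formula for $1/y$ gives

$$\sum_{l=0}^N(-1)^l\binom Nl\frac1{y_l}=\frac{N!\,(4N)^{-N}}{\prod_ly_l}\ge(4e)^{-N}.$$

Since $\log(8e)<3.2$, the two prior means of $\mu$ differ by at least

$$\frac d{2p}(8e)^{-N}\ge c\,\frac dp\,n^{-0.8\varepsilon}.$$

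Under either prior, $\mu$ has standard deviation at most $\sqrt d/p\le(d/p)n^{-1/4}$. This is negligible compared with the gap.

Suppose an estimator had error below $(d/p)n^{-\varepsilon}$ with probability at least $2/3$ throughout $\mathcal P_d$. Comparing it with the midpoint of the two prior means would give a test whose two error probabilities sum to at most $2/3+o(1)$. This contradicts the total variation bound. ∎
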